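\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\pa}{\partial}
\newcommand{\go}{\omega}
\newcommand{\gl}{\lambda}
\newcommand{\gs}{\sigma}
\DeclareMathOperator{\Ai}{Ai}
\DeclareMathOperator{\Bi}{Bi}
\DeclareMathOperator{\BB}{B}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\WF}{WF}
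\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Continuous spectrum in convex domains]{On the continuous spectrum of gravito-inertial waves in three-dimensional convex domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The small oscillations of a rotating or stratified incompressible fluid are governed by the Poincar\'e operator, whose eigenmodes are complete in an ellipsoid.
We prove that they are incomplete for an open and dense set of smooth strictly convex domains of $\R^3$.
For inertial waves, for internal gravity waves, and for gravito-inertial waves with vertical rotation, the absolutely continuous spectrum of a generic strictly convex domain is the whole spectrum.
It is produced by wave attractors lying on the boundary, which are closed curves of constant slope.
For an open and dense set of frequencies, a suitable smooth periodic force makes the energy grow linearly in time, while the energy away from one such curve stays bounded.
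We also show that completeness of the modes implies a closure theorem of Poncelet type on the boundary.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The physics of the problem}
A fluid with rotation vector $\Omega$ and Brunt--V\"ais\"al\"a frequency $N$ supports gravito-inertial waves. They are called inertial waves if $N=0$, and internal gravity waves if $\Omega=0$.
Their frequency depends on the direction of the wave vector and not on its length, so that arbitrarily small scales occur at a fixed frequency.
The spectral problem in a closed container goes back to Poincar\'e \cite{Poi} and Sobolev \cite{Sob}.
A basic question, raised for rotating fluids by Greenspan \cite{Gre}, is whether every motion of finite energy is a superposition of normal modes.
This is true in ellipsoids, where the modes are polynomial \cite{BR,Ive,CV26,VC}.

Planar containers behave differently. Rays can converge to limit cycles, called \emph{attractors}, which were predicted in \cite{ML} and observed in \cite{MBSL}.
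The continuous spectrum of the planar problem was studied by Ralston \cite{Ral} and Fokin \cite{Fok}.
The microlocal theory of attractors was founded, on closed surfaces, by Colin de Verdi\`ere and Saint-Raymond \cite{CS} (see also \cite{DZ}). It was carried over to planar domains by Dyatlov, Wang and Zworski \cite{DWZ}, and now includes corners \cite{Li} and viscosity \cite{JW}.

Much less is known in dimension three.
Limit cycles have been found numerically in particular containers \cite{PMD,FL}, and rays guided by the critical slope of a channel are described in \cite{BMH}.
The proofs of continuous spectrum that we know of need a special geometry, such as a reduction to a planar problem or an edge \cite{Tro}.
Our starting point is the paper \cite{CV24} of Colin de Verdi\`ere and Vidal. At low frequencies, when rotation and stratification make the pressure equation elliptic, they reduce the problem to a pseudo-differential equation on the boundary. They predict attractors for the corresponding surface waves, or Kelvin waves, under a Morse--Smale assumption.

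We prove here that attractors on the boundary exist in generic convex domains and that they trap energy.
Moreover, they are not limited to low frequencies: they also exist where the pressure equation is hyperbolic, in particular for pure inertial waves and for pure internal waves.
The answer to Greenspan's question is therefore negative for an open and dense set of smooth strictly convex containers.

\subsection{Introduction to the method}
The waves that we construct follow curves of the boundary whose tangents lie on a quadratic cone fixed by the frequency. Without tilt of the rotation axis, these are curves of constant slope.
Such a curve climbs until the boundary becomes too flat, has a cusp at this \emph{critical latitude}, and goes down again.
This defines a diffeomorphism of the circle, and the attractors are its attracting periodic orbits.

At low frequencies the attractors carry Kelvin waves. At the other frequencies that we consider, they carry whispering gallery waves, whose profile is an Airy function as in classical diffraction theory \cite{BaBu}.
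The main difficulty is that the boundary is then characteristic at each cusp, where the usual constructions near a glancing point do not apply.
As in \cite{DWZ}, we write the pressure as a single layer potential. We then express the boundary operators as averages over the chords of the domain, and in this form the cusps play no special role.
A scattering argument turns the resulting singular solutions into absolutely continuous spectrum. It uses one closed curve, and needs no information on the rays that cross the interior.

The main theorem is stated in \S\ref{sec:poincare}.
In \S\ref{sec:pressure} we derive the boundary equation and relate it to the spectrum.
The rays are studied in \S\ref{sec:rays}.
The boundary equation is computed near an attractor in \S\ref{sec:comput} and solved in \S\ref{sec:solve}, which completes the proof.
Domains with complete modes are discussed in \S\ref{sec:complete}, and open questions in \S\ref{sec:persp}.

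\section{The Poincar\'e operator}\label{sec:poincare}

Let $\mathcal C$ be the set of compact convex bodies $D\subset\R^3$ whose boundary is smooth ($C^\infty$) with positive Gauss curvature.
The support function identifies $\mathcal C$ with an open subset of $C^\infty(S^2)$, so that $\mathcal C$ is a Baire space.
We write $n$ for the outward unit normal. Elements of $C^\infty(D)$ are smooth up to the boundary.

We fix a constant $N\geq0$ and a constant vector $F=2\Omega$, not both zero, and put $f=|F|$. Gravity points along $-e_3$.
The velocity $u$, the rescaled density $\rho$ and the pressure $p$ satisfy
\[
\pa_tu+F\wedge u+N\rho\,e_3=-\nabla p,\quad \pa_t\rho=Nu_3,\quad \dive u=0,\quad n\cdot u|_{\pa D}=0 .
\]
Let $\cH\subset L^2(D,\C^4)$ be the space of pairs $U=(u,\rho)$ with $u$ orthogonal to all gradients, and let $\Pi_0$ be the orthogonal projector on $\cH$. The equations become $\pa_tU=i\cP U$, where
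\[
\cP=\Pi_0\,iA\,\Pi_0,\qquad A(u,\rho)=(F\wedge u+N\rho\,e_3,\,-Nu_3).
\]
The \emph{Poincar\'e operator} $\cP$ is bounded and self-adjoint on $\cH$. The characteristic polynomial of $iA$ is
\[
\delta(\go)=\go^4-(N^2+f^2)\go^2+N^2F_3^2=(\go^2-\go_-^2)(\go^2-\go_+^2),\qquad 0\le\go_-\le\go_+ .
\]
Hence $\gs(\cP)\subset[-\go_+,\go_+]$. Complex conjugation changes $\cP$ into $-\cP$, so we work with positive frequencies.

Put $\go_*=N|F_3|/f$ if $f\ne0$, and $\go_*=N$ if $f=0$. Then $\go_-\le\go_*\le N\le\go_+$. We consider the open set
\[
\cJ=\big(\,]0,\go_*[\,\setminus\{\go_-\}\big)\ \cup\ ]N,\go_+[ .
\]
It is never empty. It is dense in $[0,\go_+]$ if $N=0$, if $\Omega=0$, or if $\Omega$ is vertical.
We also consider the forced equation
\begin{equation}\label{eq:forced}
\pa_tU=i\cP U+e^{i\go t}R,\qquad U(0)=0 .
\end{equation}

\begin{theorem}\label{theo:main}
\begin{enumerate}
\item[(a)] Let $J\subset\cJ$ be an open interval. For all $D$ in an open and dense subset of $\mathcal C$, the absolutely continuous spectrum $\gs_{ac}(\cP)$ contains an open subinterval of $J$. In particular, the eigenvectors of $\cP$ are not complete.
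\item[(b)] For all $D$ in a dense $G_\delta$ subset of $\mathcal C$, we have $\cJ\subset\gs_{ac}(\cP)$. If $N=0$, if $\Omega=0$, or if $\Omega$ is vertical, this gives
\[
\gs_{ac}(\cP)=\gs(\cP)=[-\go_+,\go_+].
\]
\item[(c)] For the same $D$ as in {\rm(b)}, and for all $\go$ in an open and dense subset of $\cJ$, there are a closed curve $\gamma\subset\pa D$ and a force $R\in\cH\cap C^\infty(D)$ such that the solution of \eqref{eq:forced} satisfies
\[
\lim_{t\to+\infty}\frac{\|U(t)\|^2}{t}\in\ ]0,+\infty[\,,\qquad \sup_{t\ge0}\|U(t)\|_{L^2(D')}<\infty
\]
for every compact set $D'\subset D\setminus\gamma$.
\end{enumerate}
\end{theorem}

By (a), there are real-analytic bodies with incomplete modes arbitrarily close to any ellipsoid.
Theorem \ref{theo:main} is proved in \S\ref{ss:proof}. It rests on Theorem \ref{theo:attr}, which applies to every $D\in\mathcal C$ having an attractor.

\section{Equations for the pressure}\label{sec:pressure}

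\subsection{Poincar\'e equation}
Let $j:\C^3\to\C^4$ be the injection $u\mapsto(u,0)$. If $\delta(\go)\neq0$, a solution of $\cP U=\go U$ has the form $U=(iA-\go)^{-1}j\nabla\phi$, where $\phi$ is a constant multiple of the pressure. Its velocity is $M_\go\nabla\phi$, with $M_\go=j^*(iA-\go)^{-1}j$.
Eliminating the density gives
\[
M_\go^{-1}=\Gamma_\go+iF\wedge\,,\qquad \Gamma_\go=\go^{-1}(N^2e_3e_3^t-\go^2).
\]
We identify symmetric matrices with quadratic forms and define
\[
\Sigma_\go=N^2(1-e_3e_3^t)+FF^t-\go^2,\qquad g_\go=\adj\Sigma_\go,\qquad W_\go=\Gamma_\go F .
\]
The eigenvalues of $\Sigma_\go$ are $\go_-^2-\go^2$, $N^2-\go^2$ and $\go_+^2-\go^2$.
So, for $\go\in\cJ$, the form $g_\go$ is positive definite if $\go<\go_-$, and has signature $(+,-,-)$ otherwise.

For a symmetric matrix $S$ and a vector $a$, one has $\adj(S+a\wedge)=\adj S+aa^t-(Sa)\wedge$.
We apply this formula to $M_\go^{-1}$, whose determinant is $-\delta/\go$, and then to $M_\go$. We obtain
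\begin{gather}
M_\go=\frac{\go}{\delta}\,(\Sigma_\go+iW_\go\wedge),\label{eq:M}\\
g_\go(w)=(W_\go\cdot w)^2+\frac{\delta}{\go^2}\,\big(\go^2|w|^2-N^2w_3^2\big).\label{eq:g}
\end{gather}
The pressure satisfies the Poincar\'e equation $\dive(\Sigma_\go\nabla\phi)=0$ and the boundary condition
\[
n\cdot\Sigma_\go\nabla\phi+\cW\phi=0,\qquad \cW=i\,n\cdot(W_\go\wedge\nabla).
\]
We identify a covector $\eta\in T_x^*\pa D\setminus0$ with a tangent vector and put
\[
w(x,\eta)=n(x)\wedge\eta/|\eta| .
\]
This unit vector spans $\ker\eta$. The operator $\cW$ is tangential, with symbol $|\eta|\,W_\go\cdot w(x,\eta)$.

\subsection{Boundary equation}
If $\im\go<0$, then $g_\go(x)=\det\Sigma_\go\,(\Sigma_\go^{-1}x\cdot x)$ does not vanish for real $x\ne0$.
We define its powers by analytic continuation from the negative imaginary axis, where $\Sigma_\go>0$.
Let $\PP=S^2/\pm$, with its area element $dw$.
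As a distribution on $\PP$, the function $g_\go^{-\nu}$ is smooth in $\go$ up to $\cJ$. This follows by integration by parts, since $dg_\go\neq0$ on the conic $\{g_\go=0\}$.
If $\re\go>0>\im\go$, the eigenvalues of $\Sigma_\go$ have arguments in $]0,\pi[$, and $\Sigma_\go^{-1}x\cdot x$ has its argument in $]-\pi,0[$. The boundary values on $\cJ$ are therefore
\begin{equation}\label{eq:branch}
g_\go^{-\nu}=\varsigma\,(g_\go+i\varsigma0)^{-\nu},\qquad \nu\in\{\tfrac12,\tfrac32\},\quad \varsigma=\operatorname{sign}(N-\go).
\end{equation}

We look for the pressure as a single layer potential
\[
\cE_\go v(x)=\frac1{4\pi}\int_{\pa D}g_\go(x-x')^{-1/2}\,v(x')\,dS(x').
\]
For $x\in\pa D$ and $w\in S^2$, let $\iota_wx=x+r(x,w)w$ be the other end of the chord through $x$ with direction $w$.
If $w$ is tangent at $x$, we put $r=0$ and denote by $\kappa(x,w)>0$ the normal curvature in the direction $w$.

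\begin{lemma}\label{lem:layer}
The operators $\cE_\go:C^\infty(\pa D)\to C^\infty(D)$ are continuous, holomorphic in $\im\go<0$, and smooth in $\go$ up to $\cJ$.
The function $\phi=\cE_\go v$ solves the Poincar\'e equation. On $\pa D$ it satisfies $\phi=\cS v$ and $n\cdot\Sigma_\go\nabla\phi=\frac12v+\cD v$, where
\begin{equation}\label{eq:SD}
\begin{aligned}
\cS v(x)&=\frac1{4\pi}\int_\PP g_\go(w)^{-1/2}\,\ell_{1/2}(x,w)\,v(\iota_wx)\,dw,\\
\cD v(x)&=-\frac{\det\Sigma_\go}{4\pi}\int_\PP g_\go(w)^{-3/2}\,\ell_{3/2}(x,w)\,v(\iota_wx)\,dw .
\end{aligned}
\end{equation}
Here $\iota_wx$ and $\ell_\nu$ are smooth on $\pa D\times\PP$. For tangent $w$ we have $\ell_{1/2}=2/\kappa$ and $\ell_{3/2}=1$.
\end{lemma}

\begin{proof}
Let $x$ be an interior point, and let the line $x+\R w$ meet $\pa D$ at $x_k=x+r_kw$, $k=1,2$. In polar coordinates centred at $x$,
\[
\cE_\go v(x)=\frac1{4\pi}\int_\PP g_\go(w)^{-1/2}\,\mathcal Av(x,w)\,dw,\qquad
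\mathcal Av(x,w)=\sum_{k=1,2}\frac{r_k\,v(x_k)}{n(x_k)\cdot w}.
\]
We claim that $\mathcal Av$ is smooth on $D\times\PP$. This is clear where $r_1\ne r_2$, so we work near a pair with $x\in\pa D$ and $w$ tangent.
Extend $v$ smoothly, and let $\varrho$ be a defining function with $\nabla\varrho=n$ on $\pa D$.
By Malgrange's preparation and division theorems,
\[
\varrho(x+rw)=e\,P(r),\qquad r\,v(x+rw)/e=e_1P(r)+c_1r+c_0 .
\]
Here $P$ is monic of degree two, $e\neq0$ and $e_1$ are smooth in $(x,w,r)$, and $c_0$, $c_1$ and the coefficients of $P$ are smooth in $(x,w)$.
Since $n(x_k)\cdot w=eP'(r_k)$, we get $\mathcal Av=c_1$, which proves the claim.
The operator $\mathcal A$ is continuous by the closed graph theorem, and the first assertion follows.

For $x\in\pa D$, the implicit function theorem applied to $\varrho(x+rw)/r$ shows that $r(x,w)$ is the product of $n(x)\cdot w$ by a smooth negative function, equal to $-2/\kappa$ for tangent $w$.
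Hence
\[
\ell_{1/2}=\frac{|r|}{|n(\iota_wx)\cdot w|},\qquad \ell_{3/2}=\frac{|n(x)\cdot w|}{|n(\iota_wx)\cdot w|}
\]
have the stated properties.
When $\Sigma_\go>0$, the function $g_\go^{-1/2}/4\pi$ is the fundamental solution of $-\dive\Sigma_\go\nabla$, and the remaining assertions are the classical jump relations written in polar coordinates. They extend by analytic continuation.
\end{proof}

The boundary condition for $\phi=\cE_\go v$ is thus the \emph{boundary equation}
\[
Kv=0,\qquad K=\tfrac12+\cD+\cW\cS .
\]
It replaces the Kelvin equation of \cite{CV24}, and it makes sense for $\go>\go_-$ as well.

We now treat $\go\in\cJ$ as a variable, with dual variable $\tau$.
The maps $\iota_w$ are smooth involutions, so $\cS$, $\cD$ and $K$ act on distributions $v(x,\go)$. By duality, $\cE v$ is then defined in the interior of $D$.

\begin{lemma}\label{lem:local}
Assume that $\WF(v)\subset\{\eta\ne0,\ g_\go(n\wedge\eta)\ge0\}$. Then $\cE v$ is smooth, up to the boundary, outside the singular support of $v$. The same holds for $\cS v$ and $\cD v$.
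\end{lemma}

\begin{proof}
By Lemma \ref{lem:layer}, we can assume that $v$ vanishes near the point $x\in D$ under consideration.
For $x'\ne x$ the kernels are conormal to $\{g_\go(x-x')=0\}$. On their wave front set, the covector at $x'$ is a nonzero multiple of the tangential part of $\xi=\Sigma_\go^{-1}(x-x')$, and $\Sigma_\go(\xi,\xi)=0$. By strict convexity,
\[
g_\go(n\wedge\xi)=\Sigma_\go(n,n)\Sigma_\go(\xi,\xi)-\Sigma_\go(n,\xi)^2=-\big(n\cdot(x-x')\big)^2<0,\qquad n=n(x').
\]
So this covector is nonzero and cannot cancel a covector of $\WF(v)$. The integral in $x'$ is smooth by the calculus of wave front sets \cite[\S8.2]{Hor}.
\end{proof}

\subsection{How does the boundary equation detect the spectrum?}
The next result converts a singular solution of the boundary equation into absolutely continuous spectrum. The proof is a form of Cook's method in scattering theory.

\begin{proposition}\label{prop:spec}
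Let $I\Subset\cJ$ be an open interval, and let $v$ be a distribution near $\pa D\times\overline I$ in $\pa D\times\R$ such that:
\begin{enumerate}
\item $\WF(v)$ and $\WF(\cS v)$ lie in $\{\eta\neq0,\ \tau<0,\ g_\go(n\wedge\eta)\ge0\}$;
\item $Kv$ is smooth;
\item there is no open subinterval $I'\subset I$ such that $\cS v$ is smooth on $\pa D\times I'$.
\end{enumerate}
Let $\gamma_\go=\{x\mid(x,\go)\in\operatorname{sing\,supp}v\}$.
Then there is a smooth function $c\ge0$ on $I$, positive on a dense open subset, with the following properties.
\begin{enumerate}
\item[(a)] For each $\chi\in C_c^\infty(I)$ there is $U_\chi\in\cH$ with spectral measure $|\chi|^2c\,d\go$. If a compact set $D'\subset D$ meets no $\gamma_\go$ with $\go\in\supp\chi$, then $\|e^{it\cP}U_\chi\|_{L^2(D')}=O(t^{-\infty})$ as $t\to+\infty$.
\item[(b)] For each $\go\in I$ there is $R\in\cH\cap C^\infty(D)$ such that the solution of \eqref{eq:forced} satisfies $\|U(t)\|^2/t\to2\pi c(\go)$ as $t\to+\infty$, and stays bounded in $L^2(D')$ for every compact $D'\subset D\setminus\gamma_\go$.
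\end{enumerate}
In particular, $I\subset\gs_{ac}(\cP)$.
\end{proposition}

\begin{proof}
We write $\widehat v(t)=\int e^{i\go t}v\,d\go$, so that $t=-\tau$. Scalar products are linear in the first variable.

\emph{Step 1: a causal pressure.}
We cut off $v$ outside a neighbourhood of $\overline I$. By (1), $\widehat v(t)$ is smooth on $\pa D$. In every $C^k$ norm it decays rapidly as $t\to-\infty$ and grows at most polynomially as $t\to+\infty$. It is also integrable in $t$ with values in some $H^{-s}(\pa D)$.
Changing $v$ by a smooth function, we can thus assume that
\[
v(\go)=\frac1{2\pi}\int_0^\infty e^{-i\go t}\,\widehat v(t)\,dt .
\]
Then $v$ is holomorphic in $\im\go<0$, is continuous up to the real axis in $H^{-s}$, and has its $C^k$ norms bounded by powers of $|\im\go|^{-1}$.
By Lemma \ref{lem:layer}, $\cE_\go v(\go)$ is holomorphic and has bounds of the same kind in $C^k(D)$ near $I$.
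Its boundary value $\phi=\cE v$ is therefore a distribution on $I$ with values in $C^\infty(D)$. For $\chi\in C_c^\infty(I)$, Stokes' formula with an almost analytic extension of $\chi$ shows that $\widehat{\chi\phi}(t)$ decays rapidly in $C^\infty(D)$ as $t\to-\infty$.

\emph{Step 2: correction of the boundary condition.}
By \eqref{eq:M}, the field $M_\go\nabla\phi$ is divergence free. Its normal component $b=\go\delta^{-1}Kv$ is smooth by (2), and has zero mean on $\pa D$.
Let $\phi_0(\cdot,\go)$ be harmonic with $\pa_n\phi_0=b$, and put
\[
Y=(iA-\go)^{-1}j\nabla\phi-j\nabla\phi_0,\qquad Q=-\Pi_0(iA-\go)j\nabla\phi_0 .
\]
Then $Y$ is a distribution on $I$ with values in $\cH$, the function $Q$ is smooth on $D\times I$, and $(\cP-\go)Y=Q$. Hence
\[
(\pa_t-i\cP)\widehat{\chi Y}=-i\,\widehat{\chi Q}.
\]
The right-hand side decays rapidly as $|t|\to\infty$, and $\widehat{\chi Y}$ decays rapidly as $t\to-\infty$. By Duhamel's formula, as $t\to+\infty$,
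\begin{equation}\label{eq:cook}
\|\widehat{\chi Y}(t)-e^{it\cP}U_\chi\|=O(t^{-\infty}),\qquad U_\chi:=-i\int_\R e^{-is\cP}\,\widehat{\chi Q}(s)\,ds .
\end{equation}
By Lemma \ref{lem:local}, $\chi Y$ is smooth over $D'$. This gives the decay in (a).

\emph{Step 3: the spectral measure.}
We integrate $\frac d{dt}\|\widehat{\chi Y}\|^2=2\im\langle\widehat{\chi Q},\widehat{\chi Y}\rangle$ over $\R$. Parseval's formula gives $\|U_\chi\|^2=\int|\chi|^2c\,d\go$, with
\[
c=4\pi\im\langle Q,Y\rangle=-4\pi\im\langle\nabla\phi_0,\nabla\phi\rangle=-4\pi\im\int_{\pa D}b\;\overline{\cS v}\,dS .
\]
So $c\geq0$, and $c$ is smooth because $\eta\ne0$ on $\WF(\cS v)$.
From $\cP\widehat{\chi Y}=\widehat{\go\chi Y}+\widehat{\chi Q}$ we get $\cP U_\chi=U_{\go\chi}$.
By polarization, $\langle\cP^kU_\chi,U_\chi\rangle=\int\go^k|\chi|^2c\,d\go$ for all $k$. This identifies the spectral measure.

Suppose that $c$ vanishes on an interval $I'$. By \eqref{eq:cook}, $\widehat{\chi Y}$ then decays rapidly in both directions for all $\chi\in C_c^\infty(I')$, so that $\nabla\phi\in C^\infty(I';L^2(D))$.
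By the trace theorem, $d_x\cS v\in C^\infty(I';H^{-1/2}(\pa D))$.
Both $\pa_\go$ and $d_x$ are elliptic on $\WF(\cS v)$, by (1). Hence $\cS v$ is smooth over $I'$, which contradicts (3).

\emph{Step 4: forced waves.}
Fix $\go_1\in I$ and take $R=-2\pi iQ(\go_1)$. Choose $\chi$ with $\chi(\go_1)=1$, and with support so small that (a) applies to $D'$.
We have $R=-i\int e^{-is\go_1}\widehat{\chi Q}(s)\,ds$, and $e^{-is\cP}-e^{-is\go_1}$ is the product of $\cP-\go_1$ by an operator of norm at most $|s|$.
So $U_\chi-R$ is in the range of $\cP-\go_1$, and the responses to the forces $R$ and $U_\chi$ differ by a bounded function of $t$. The response to $U_\chi$ is
\[
\int_0^te^{i\go_1(t-s)}e^{is\cP}U_\chi\,ds .
\]
It is bounded in $L^2(D')$ by (a). By the spectral theorem and Fej\'er's theorem, its squared norm is $2\pi c(\go_1)t+o(t)$.
\end{proof}

\section{Dynamics of rays}\label{sec:rays}

\subsection{Dispersion relation}\label{ss:disp}
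For $\go\in\cJ$ we define a Lorentzian form by
\[
q_\go(w)=\go^2|w|^2-N^2w_3^2\quad\text{if }\go<\go_*,\qquad q_\go=g_\go\quad\text{if }\go>N .
\]
Its null cone meets $S^2$ in two opposite ovals. We select one of them, $O_\go$, as follows.
\begin{enumerate}
\item[(i)] \emph{$f\ne0$ and $\go<\go_*$.} The form $\Gamma_\go=-q_\go/\go$ has signature $(+,-,-)$, and $\Gamma_\go(F,F)>0$. So $W_\go\cdot w=\Gamma_\go(F,w)$ does not vanish on the ovals. We take the oval where $W_\go\cdot w<0$. By \eqref{eq:g}, $g_\go=(W_\go\cdot w)^2>0$ on $O_\go$.
\item[(ii)] \emph{$\go>N$.} Here $\delta<0$, and \eqref{eq:g} shows again that $W_\go\cdot w\ne0$ on the ovals. We make the same choice.
\item[(iii)] \emph{$f=0$.} Here $W_\go=0$, and $g_\go$ is a nonzero multiple of $q_\go$. We take the oval where $w_3>0$.
\end{enumerate}
Case (i) is that of Kelvin waves; on a plane wall they are the edge waves of Rhines \cite{Rhi}. Cases (ii) and (iii) are those of whispering gallery waves. Pure inertial waves fall under (ii).

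On $O_\go$, the derivative $\pa_\go q_\go(w)$ is $2\go$ or $2\go\det\Sigma_\go\,|\Sigma_\go^{-1}w|^2$, so it is nonzero.
For $\go$ in a small interval, the condition $w(x,\eta)\in O_\go$ can thus be written as a dispersion relation
\[
\go=h(x,\eta).
\]
The function $h$ depends only on $w(x,\eta)$ and has no critical point. The \emph{rays} are the trajectories of $Z=-X_h$, where $X_h=\pa_\eta h\cdot\pa_x-\pa_xh\cdot\pa_\eta$. We consider them modulo dilations of $\eta$.

We identify the unit cotangent bundle with $\mathcal U=\{(x,w)\in\pa D\times S^2\mid n(x)\cdot w=0\}$. By means of the Gauss map, $(x,w)\mapsto w$ is a circle bundle over $S^2$.
The contact plane $\{\eta\cdot dx=0\}$ is $\{dx\parallel w\}$. Differentiating $n\cdot w=0$, we see that it has the equation
\begin{equation}\label{eq:conn}
dx=-\frac{n(x)\cdot dw}{\kappa(x,w)}\,w .
\end{equation}
The contact planes are thus the horizontal planes of a connection on $\mathcal U\to S^2$.
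The form $dh$ vanishes on the fibres of this bundle and $\eta\cdot dx$ does not, so $Z$ is nowhere radial.
Since $Z$ annihilates both forms, \emph{the rays of frequency $\go$ are the horizontal lifts of $O_\go$}. They foliate a torus.

On $\pa D$ a ray is a null curve of $q_\go$. Let $w(\theta)$ parametrize $O_\go$. By \eqref{eq:conn}, this curve is regular unless $n\cdot\dot w=0$, that is, unless the tangent plane is tangent to the cone. These exceptional points are the cusps. They are isolated on each ray: the derivative of $n\cdot\dot w$ at a cusp is $n\cdot\ddot w$, which is nonzero because $w,\dot w,\ddot w$ are independent.
At a regular point, the tangent plane contains exactly two null lines.

We call \emph{attractor} a closed ray whose first return map on the torus, in the direction of $Z$, has derivative less than $1$. Attractors persist under small changes of $\go$ and of $D$.

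\subsection{Existence of attractors}

\begin{lemma}\label{lem:circle}
Let $D\in\mathcal C$. The frequencies that have a closed ray are dense in $\cJ$.
If $\go_0$ has both a closed ray and a non-closed ray, then there are attractors at frequencies arbitrarily close to $\go_0$.
\end{lemma}

\begin{proof}
For $\go$ in a small interval, the ovals fill an annulus with coordinates $(\theta,\go)$.
We choose a fibre coordinate $s\in\R/\mathbb Z$ over this annulus, constant along the horizontal lifts of $\pa_\go$.
The horizontal lift of $\pa_\theta$ is $\pa_\theta+a(\theta,s,\go)\pa_s$, and the contact condition means that $\pa_\go a\ne0$.
So the holonomy along $O_\go$ lifts to a diffeomorphism $H_\go$ of $\R$ with $\pa_\go H_\go\ne0$ everywhere.
The rotation number of such a family is continuous, and is strictly monotone wherever it is irrational \cite[\S11.1]{KH}. It therefore takes a rational value on every interval. This proves the first assertion.

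Let $p/k$ be the rotation number at $\go_0$, and put $\psi_\go(s)=H_\go^k(s)-s-p$.
The periodic function $\psi_{\go_0}$ has a zero and does not vanish identically. Since $\pa_\go\psi_\go\ne0$, the function $\psi_\go$ takes both signs for all $\go$ in an open interval with endpoint $\go_0$.
By Sard's theorem, its zeros are simple for almost all these $\go$. There is then a zero with $\psi_\go'>0$ and a zero with $\psi'_\go<0$. One of them is an attractor, whichever the direction of $Z$.
\end{proof}

\begin{proposition}\label{prop:generic}
For each open interval $J\subset\cJ$, the set $\mathcal C_J$ of bodies that have an attractor at some frequency of $J$ is open and dense in $\mathcal C$.
\end{proposition}

\begin{proof}
Only density needs a proof. Let $D\notin\mathcal C_J$. By Lemma \ref{lem:circle}, all rays are closed for some $\go\in J$. They close after the same number $k$ of turns around $O_\go$.
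Choose two of them, $\gamma_0$ and $\gamma_1$.
Near a regular point of $\pa D$ the torus has two sheets, which carry transverse line fields. So there is a regular point $x_1$ of $\gamma_1$ that is visited only once by $\gamma_0\cup\gamma_1$.

Take coordinates $(s_1,s_2)$ near $x_1$ in which the rays on the sheet of $\gamma_1$ are the curves $s_2=\text{const}$.
Let $\chi\ge0$ have small support, with $\chi(x_1)>0$. We deform the boundary by $x_\mu=x+\mu\,\chi(x)\,q_\go^{-1}n(x)$. For small $\mu$ the new body is in $\mathcal C$, and
\[
q_\go(\pa_1x_\mu)=2\mu\chi\,\pa_1n\cdot\pa_1x+O(\mu^2).
\]
The new rays satisfy
\[
\frac{ds_2}{ds_1}=-\mu\chi\,\frac{\pa_1n\cdot\pa_1x}{q_\go(\pa_1x,\pa_2x)}+O(\mu^2).
\]
The numerator is positive by convexity, and the denominator is nonzero at a regular point.
Hence, for small $\mu\ne0$, the perturbation of $\gamma_1$ does not close after $k$ turns.
The ray $\gamma_0$ is unchanged, and so is the rotation number. The perturbed ray is therefore not closed at all, and the new body is in $\mathcal C_J$ by Lemma \ref{lem:circle}.
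\end{proof}

\subsection{Time along an attractor}\label{ss:time}
We now fix an attractor at frequency $\go_0$, and follow it for $\go$ in a small interval $I\ni\go_0$.
Let $\cL_\go\subset T^*\pa D\setminus0$ be the cone over it, and let $\gamma_\go$ be its projection to $\pa D$. Put $\cL=\bigcup_{\go\in I}\cL_\go$, so that $\go=h$ on $\cL$.
Each $\cL_\go$ is a conic Lagrangian manifold, including above the cusps. Hence
\begin{equation}\label{eq:T}
\eta\cdot dx|_{\cL}=T\,d\go
\end{equation}
for a function $T$ on $\cL$, homogeneous of degree one.

The Lie derivative of $\eta\cdot dx$ along $Z$ is $dh$. This has two consequences.
First, the return map in $\{h=\go\}$ preserves $\eta\cdot dx$. It is thus the cotangent lift of the return map on the torus, and one turn around the attractor multiplies $\eta$ by a number $\Lambda>1$.
Second, $ZT=1$. If the turn takes the time $t_0>0$, then $\Lambda T=T+t_0$, so that
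\[
T>0\quad\text{on }\cL .
\]
The vector field $V=TZ$ commutes with dilations and satisfies $VT=T$. We can therefore choose coordinates $(T,\theta,\go)\in\,]0,\infty[\,\times S^1\times I$ on $\cL$, with $\theta$ homogeneous of degree zero, in which
\begin{equation}\label{eq:V}
V=T\pa_T+\alpha(\go)\pa_\theta,\qquad\alpha>0 .
\end{equation}

\section{Computing the boundary equation}\label{sec:comput}

\subsection{Distributions carried by an attractor}
Near any point of $\cL$ there are coordinates $x$ on $\pa D$ such that $(\eta,\go)$ are coordinates on $\cL$ \cite[Theorem 21.2.16]{Hor}.
By \eqref{eq:T}, the function $\Theta=x\cdot\eta|_\cL$ satisfies $\pa_\eta\Theta=x$ and $\pa_\go\Theta=T$.
We write $\gl$ for the function $|\eta|$ on $\cL$, the length being that of $\R^3$.

Let $\varphi$ be a smooth real function on $\cL$, homogeneous of degree $1/3$. It will be chosen in \S\ref{sec:solve}.
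We denote by $\cI^m$ the space of finite sums of smooth functions on $\pa D\times I$ and of distributions
\begin{equation}\label{eq:class}
v(x,\go)=\chi(x)\int_{\R^2}e^{i(x\cdot\eta-\Theta(\eta,\go)+\varphi(\eta,\go))}\,a(\eta,\go)\,d\eta .
\end{equation}
Here $a$ belongs, with all its derivatives in $\go$, to the usual symbol class $S^m=S^m_{1,0}$. It is supported in a small cone, and the cutoff $\chi$ equals $1$ near the corresponding points of $\pa D$.
Integration by parts gives
\begin{equation}\label{eq:WF}
\WF(v)\subset\{(x,\eta)\in\cL_\go,\ \tau=-T(x,\eta)\}\qquad\text{for }v\in\cI^m .
\end{equation}

These are Lagrangian distributions whose amplitudes contain the factor $e^{i\varphi}$. Their symbol calculus follows from the usual one \cite[\S25.1]{Hor} if we treat $\epsilon=\gl^{-2/3}$ as an independent small parameter.
Indeed, the Fourier transform of \eqref{eq:class} in another chart is a stationary phase integral, with large parameter $\gl$, in which $\epsilon\varphi$ is added to the usual phase.
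The critical value changes by $\epsilon\varphi+O(\epsilon^2)$, and $\gl\epsilon^2=\gl^{-1/3}$.
So the form \eqref{eq:class} is preserved. Modulo $S^{m-1/3}$, the amplitude is multiplied by the usual transition function, which is nonzero and homogeneous of degree zero.
These functions define a complex line bundle over $S^1\times I$, which we trivialize. We obtain a principal symbol isomorphism
\[
\cI^m/\cI^{m-1/3}\simeq S^m(\cL)/S^{m-1/3}(\cL).
\]
Pseudo-differential operators multiply it by their principal symbol. Asymptotic sums exist as usual, and $\bigcap_m\cI^m$ consists of smooth functions.

\subsection{Action of the layer operators}
We put $G(x,\eta,\go)=g_\go(w(x,\eta))$. In case (i), $G>0$ on $\cL$.
In cases (ii) and (iii), $G$ is a nonzero multiple of $\go-h$, so that $X_G$ is a nonzero multiple of $Z$ on $\cL$. In these two cases we define, on $\cL$,
\[
\Delta=|\det\Sigma_\go|,\qquad\beta=\Big(\frac{\gl}{2\kappa\Delta}\Big)^{2/3},\qquad\kappa=\kappa\big(x,w(x,\eta)\big).
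\]
We also use the solution $\BB=\Bi-i\varsigma\Ai$ of the Airy equation. It has no real zero, and $\Ai\BB'-\Ai'\BB=1/\pi$.

\begin{proposition}\label{prop:airy}
In case {\rm(i)}, $\cS$ and $\cD$ act on $\cI^m$, modulo smooth functions, as classical pseudo-differential operators of order $-1$ depending smoothly on $\go$. The principal symbol of $\cS$ near $\cL$ is $(2|\eta|\sqrt G)^{-1}$.

In cases {\rm(ii)} and {\rm(iii)}, define
\[
p_\cS(z)=\varsigma\pi\gl^{-1}\beta^{1/2}(\Ai\BB)(\beta z),\qquad p_\cD(z)=-\frac\pi2\,(\Ai\BB)'(\beta z).
\]
Let $(p,\mu)$ be $(p_\cS,-2/3)$ for $\cS$ and $(p_\cD,0)$ for $\cD$. Each operator maps $\cI^m$ to $\cI^{m+\mu}$. In a chart, it changes the amplitude $a$ into
\begin{equation}\label{eq:action}
p(z)\,a-i\,p'(z)\,X_Ga+p_1a\quad\text{modulo }S^{m+\mu-2/3},\qquad z=X_G\varphi .
\end{equation}
The function $p_1$ is smooth, homogeneous of degree $\mu-1/3$, and independent of $a$.
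\end{proposition}

For the Helmholtz equation, Galkowski \cite{Gal} obtained a description of the layer operators by products of Airy functions, using the Melrose--Taylor parametrix. We argue directly from \eqref{eq:SD}, in order to include the characteristic points of the boundary.

\begin{proof}
For $\nu\in\{\frac12,\frac32\}$, let
\[
\cT_\nu v(x)=C_\nu\int_{\varsigma\gs>0}\int_\PP e^{i\gs g_\go(w)}\,|\gs|^{\nu-1}\,\ell_\nu(x,w)\,v(\iota_wx)\,dw\,d\gs,\qquad C_\nu=\frac{e^{-i\varsigma\pi\nu/2}}{\Gamma(\nu)} .
\]
By \eqref{eq:branch} and \eqref{eq:SD}, $\cS=\varsigma\cT_{1/2}/4\pi$ and $\cD=-\varsigma\det\Sigma_\go\,\cT_{3/2}/4\pi$. Note that $-\varsigma\det\Sigma_\go=\Delta$ when $\go>\go_-$.

By a partition of unity, we can take $v$ of the form \eqref{eq:class}, with $\chi$ and $a$ supported as close as we wish to a point $(x_0,\eta_0)\in\cL$ and its dilates.
By Lemma \ref{lem:local}, it is enough to study $\cT_\nu v$ near $x_0$.
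The frequency is a smooth parameter in all that follows, and we omit it.

\emph{Step 1: the integral over the chords.}
The function $e^{-ix\cdot\eta}\cT_\nu(\chi e^{ix\cdot\eta})$ is an integral in $(w,\gs)$ with the phase
\begin{equation}\label{eq:phase}
\gs g(w)+\eta\cdot(\iota_wx-x).
\end{equation}
Because of $\chi$, only directions $w$ close to the tangent plane occur.
At a tangent direction, the differential of the phase in $w$ is $\gs\,dg+(\eta\cdot w)\,dr$, with $dr=-2\kappa^{-1}n\cdot dw$.

We claim that, for $(x,\eta)=(x_0,\eta_0)$, there is no critical point in $(w,\gs)$ with $w$ tangent and $\gs\ne0$.
At such a point $g(w)=0$, so $dg\neq0$. It follows that $\eta_0\cdot w\ne0$ and that $dg$ is proportional to $n\cdot dw$.
The tangent plane is then tangent to the cone $\{g=0\}$ along $\R w$, and $g<0$ on this plane outside $\R w$.
But the tangent vector $w(x_0,\eta_0)$ is not in $\R w$, and $g\geq0$ on it by \S\ref{ss:disp}. This proves the claim.

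Fix a small $y_0>0$. By the claim and by compactness, if the supports are small enough, the gradient of \eqref{eq:phase} in $w$ is bounded below by a multiple of $|\gs|+|\eta|$ when $|\gs|\ge y_0|\eta|$ and $g(w)$ is small.
We integrate by parts in $w$ there, and in $\gs$ where $g(w)$ is not small. The region $|\gs|\ge y_0|\eta|$ contributes $O(|\eta|^{-\infty})$, and we remove it by a smooth cutoff.

For $\gs=0$, the only critical point in $w\in\PP$ is $w_0=w(x,\eta)$. Up to terms of third order, the phase near $w_0$ is
\[
-\frac2\kappa\,(n\cdot w)(\eta\cdot w)+\text{const}\cdot(n\cdot w)^2 .
\]
Its Hessian has signature zero and determinant $-4|\eta|^2/\kappa^2$. \emph{This holds at the cusps too.}
For $|\gs|\le2y_0|\eta|$, stationary phase in $w$ gives, modulo $O(|\eta|^{-\infty})$,
\begin{equation}\label{eq:symbol}
e^{-ix\cdot\eta}\cT_\nu(\chi e^{ix\cdot\eta})=C_\nu\int_{\varsigma\gs>0}e^{i\Phi(x,\eta,\gs)}\,|\gs|^{\nu-1}\,e_\nu(x,\eta,\gs)\,d\gs .
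\end{equation}
Here $\Phi=\gs G+O(\gs^2/|\eta|)$ is homogeneous of degree one in $(\eta,\gs)$. The amplitude $e_\nu$ is a classical symbol of order $-1$, whose principal part at $\gs=0$ is $\pi\kappa\ell_\nu(x,w_0)/|\eta|$ where $\chi=1$.

In case (i) we have $\varsigma=1$ and $\pa_\gs\Phi>0$. Only the endpoint $\gs=0$ contributes, and \eqref{eq:symbol} is a classical symbol with principal part $\pi\kappa\ell_\nu|\eta|^{-1}G^{-\nu}$. This proves the first assertion. From now on we are in case (ii) or (iii).

\emph{Step 2: the new amplitude.}
We insert \eqref{eq:symbol} into \eqref{eq:class}, cut off in $x$, and take the Fourier transform at $\eta=\gl\hat\eta$.
We write the integration variables as $\gl\vartheta$ and $\gs=\gl y$. Integration by parts in $x$ restricts $\vartheta$ to a neighbourhood of $\hat\eta$.
With $\epsilon=\gl^{-2/3}$, the phase is $\gl$ times
\[
x\cdot(\vartheta-\hat\eta)-\Theta(\vartheta)+\epsilon\varphi(\vartheta)+\Phi(x,\vartheta,y).
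\]
For $y=0$ it has the single nondegenerate critical point $\vartheta=\hat\eta$, $x=\Theta'(\hat\eta)-\epsilon\varphi'(\hat\eta)$.
We apply stationary phase in $(x,\vartheta)$, with small parameters $(y,\epsilon)$, and write the critical value as $-\Theta(\hat\eta)+\epsilon\varphi(\hat\eta)+\Psi(y,\epsilon)$.
Then $\cT_\nu v$ has the form \eqref{eq:class}, with the amplitude
\begin{equation}\label{eq:new}
C_\nu\,\gl^{\nu-1}\int_{\varsigma y>0}e^{i\gl\Psi(y,\epsilon)}\,|y|^{\nu-1}\,\tilde a(\eta,y)\,dy .
\end{equation}
The symbol $\tilde a\in S^m$ is smooth in $y$, with small support in $y$. Modulo $S^{m-2/3}$ it equals $e(\hat\eta,y)\,a(\gl\vartheta(y))$, where $e(\hat\eta,0)=\pi\kappa\ell_\nu$, and $\vartheta(y)=\hat\eta-y\,\pa_xG+O(y^2)$ is the critical point for $\epsilon=0$.
In the coordinates $\eta$ on $\cL_\go$ we have $X_G=-\pa_xG\cdot\pa_\eta$. Thus
\begin{equation}\label{eq:taylor}
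\tilde a=\pi\kappa\ell_\nu\,(a+\gl y\,X_Ga)+y\,\pa_ye(\hat\eta,0)\,a\quad\text{modulo }y^2S^m+S^{m-2/3}.
\end{equation}

As for the phase, $\Psi(0,\epsilon)=0$ and
\[
\pa_y\Psi(0,\epsilon)=G(\Theta'-\epsilon\varphi',\hat\eta)=\epsilon\,X_G\varphi(\hat\eta)+O(\epsilon^2).
\]
With Lemma \ref{lem:cubic} below, this gives smooth functions $k$ and $\zeta$ such that
\begin{equation}\label{eq:Psi}
\Psi=y^3k(y)+\epsilon y\,\zeta(y,\epsilon),\qquad k(0)=\tfrac13\kappa^2\Delta^2,\quad\zeta(0,0)=X_G\varphi(\hat\eta).
\end{equation}

\emph{Step 3: the Airy integral.}
We apply Lemma \ref{lem:osc} to each term of \eqref{eq:taylor}. Each factor $y$ lowers the order by $1/3$.
So \eqref{eq:new} is a symbol of order $m+2\nu/3-1$. Returning to $\gs=\gl y$, we see that it has the form \eqref{eq:action} with $p=\pi\kappa\ell_\nu\gl^{-1}m_\nu$, where
\[
m_\nu(z)=C_\nu\int_{\varsigma\gs>0}\exp i\Big(\gs z+\frac{\gs^3}{12\beta^3}\Big)\,|\gs|^{\nu-1}\,d\gs .
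\]
Indeed, the term $\gs X_Ga$ produces $-ip'X_Ga$, and the other terms of relative order $\gl^{-1/3}$ are multiples of $a$.
By \eqref{eq:reid}, $m_{1/2}(z)=2\pi\beta^{1/2}(\Ai\BB)(\beta z)$. Moreover $m_{3/2}=-2m_{1/2}'$.
The formulas for $p_\cS$ and $p_\cD$ follow from $\ell_{1/2}=2/\kappa$, $\ell_{3/2}=1$ and $\kappa\Delta\beta^{3/2}=\gl/2$.
\end{proof}

\subsection{The cubic term}

\begin{lemma}\label{lem:cubic}
We have $\pa_y\Psi(y,0)=\kappa^2\Delta^2y^2+O(y^3)$.
\end{lemma}

\begin{proof}
The Taylor coefficients of $\Psi$ are continuous in $\hat\eta$, and the cusps are isolated. So we can work near a regular point of $\gamma_\go$. There, the rays on the sheet of the attractor are the level curves of a function $s$ with $ds\neq0$.

Let $(x,w,\vartheta)$ be the critical point for the parameters $(y,0)$. Then $\pa_y\Psi(y,0)=g(w)$.
Stationarity in $\vartheta$ gives $(\iota_wx,\vartheta)\in\cL_\go$. So $\vartheta=\mu\,ds$ at the point $\iota_wx$, with $|\mu\,ds|=1+O(y)$.
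We freeze $x$ and $\mu$. Then $w$ is a critical point of $yg+\psi$, where
\[
\psi(w)=\mu\big(s(\iota_wx)-s(x)\big).
\]
Let $w_0\in O_\go$ be the direction of the level curve through $x$. As in Step 1, $\psi$ has a saddle at $w_0$, with Hessian determinant $-4\kappa^{-2}(1+O(y))$.
It vanishes on the curve $\Xi\subset\PP$ formed by the directions of the chords from $x$ to the nearby points of this level curve.

Parametrize $O_\go$ by arc length from $w_0$. The velocity of the level curve is a nonzero multiple of the corresponding point of $O_\go$. Its chord between the parameters $0$ and $2u$ is therefore parallel to
\[
w_0+\big(u+O(u^2)\big)\dot w+\tfrac23u^2\ddot w+O(u^3).
\]
Since $g(w_0,\dot w)=0$ and $g(w_0,\ddot w)=-g(\dot w)$, we get $g=-\frac13g(\dot w)u^2+O(u^3)$ on $\Xi$.
Computing $\det g=\Delta^2$ in an orthonormal basis that begins with $w_0,\dot w$ gives $\Delta^2=-\frac14|dg|^2g(\dot w)$, where $dg$ is taken at $w_0$.

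By the Morse lemma there are coordinates $(u,u')$ near $w_0$ in which $\Xi=\{u'=0\}$ and $\psi=k_1uu'$. We scale them so that $du'=dg$ at $w_0$, and so that $u$ is the arc length on $\Xi$ to first order. Then
\[
g=u'+k_2u^2+O\big(u'^2+|uu'|+|u|^3\big),\qquad k_2=\frac{4\Delta^2}{3|dg|^2},\qquad k_1^2=\frac{4+O(y)}{\kappa^2|dg|^2}.
\]
The critical point of $yg+\psi$ is $u=-y/k_1+O(y^2)$, $u'=2k_2y^2/k_1^2+O(y^3)$. At this point,
\[
g=3k_2y^2/k_1^2+O(y^3)=\kappa^2\Delta^2y^2+O(y^3).\qedhere
\]
\end{proof}

\section{Solving the boundary equation}\label{sec:solve}

\begin{theorem}\label{theo:attr}
Let $D\in\mathcal C$ have an attractor at a frequency $\go_0\in\cJ$, and let $\gamma_\go\subset\pa D$ be its continuation to nearby frequencies.
Then the conclusions of Proposition \ref{prop:spec} hold, with these curves $\gamma_\go$, on an open interval $I\ni\go_0$. In particular, $I\subset\gs_{ac}(\cP)$.
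\end{theorem}

We first show that, for a suitable $\varphi$, the operator $K$ maps $\cI^m$ to $\cI^{m+\mu}$ and acts on principal symbols by
\begin{equation}\label{eq:transport}
a\longmapsto e\,(V+k)\,a .
\end{equation}
Here $\mu$, $e$ and $k$ do not depend on $m$. The function $e$ is nowhere zero and homogeneous of degree $\mu$, and $k$ is homogeneous of degree zero.
It is enough to check this in charts, since the action on principal symbols is globally defined.

\subsection{Kelvin waves}
In case (i) we take $\varphi=0$. By Proposition \ref{prop:airy} and \eqref{eq:g}, $K$ acts as a classical pseudo-differential operator with principal symbol
\[
\frac{\sqrt G+W_\go\cdot w}{2\sqrt G}=\frac{\delta\,q_\go(w)}{2\go^2\sqrt G\,(\sqrt G-W_\go\cdot w)} .
\]
Near $\cL$ this is a nonzero multiple of $\go-h$. The usual transport equation \cite[Theorem 25.2.4]{Hor} gives \eqref{eq:transport} with $\mu=-1$. The principal symbol of $\cS$ does not vanish.

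\subsection{Whispering gallery waves}
In cases (ii) and (iii), the Wronskian relation gives
\begin{equation}\label{eq:wr}
\tfrac12+p_\cD(z)=-\pi\,(\Ai'\BB)(\beta z).
\end{equation}
Let $\zeta_0<0$ be a zero of $\Ai$ in case (ii), and a zero of $\Ai'$ in case (iii). We choose $\varphi$ such that
\[
\beta\,X_G\varphi=\zeta_0 .
\]
This equation reads $V\varphi=b$, with $b$ real and homogeneous of degree $1/3$. By \eqref{eq:V}, it has the smooth homogeneous solution $\varphi=\int_{-\infty}^0b\circ\exp(sV)\,ds$.

In case (ii), we have $p_\cS(z)=0$ and $p_\cS'(z)\neq0$. So $\cS$ maps $\cI^m$ to $\cI^{m-1}$, and the principal symbol of $Kv$ is
\[
\gl\,(W_\go\cdot w)\,\big(-ip_\cS'(z)X_Ga+p_1a\big)+\big(\tfrac12+p_\cD(z)\big)a .
\]
Since $W_\go\cdot w\ne0$, this is \eqref{eq:transport} with $\mu=0$. By \eqref{eq:wr}, the principal symbol of $\frac12+\cD$ does not vanish.

In case (iii), we have $K=\frac12+\cD$, and \eqref{eq:wr} vanishes. Moreover $p_\cD'(z)=-\pi\beta\zeta_0(\Ai\BB)(\zeta_0)\ne0$.
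So \eqref{eq:action} gives \eqref{eq:transport} with $\mu=-1/3$. The principal symbol $p_\cS(z)$ of $\cS$ does not vanish.

\subsection{Proof of Theorem \ref{theo:attr}}
We change the trivialization of the principal symbol by the exponential of a function of $(\theta,\go)$, so as to replace $k$ by its mean in $\theta$. We call this mean $-m(\go)\in\C$.
After shrinking $I$, we can choose $m_0\in\R$ with $m_0-1/3<\re m(\go)<m_0$ on $\overline I$.

The symbol $a_0=T^{m(\go)}$ belongs to $S^{m_0}$ and satisfies $(V-m)a_0=0$.
If $v_0\in\cI^{m_0}$ has this principal symbol, then $Kv_0\in\cI^{m_0+\mu-1/3}$.
Next, let $b\in S^{m'}$ with $m'\le m_0-1/3$. For $T\ge1$, the equation $(V-m)a=b$ has the solution
\[
a=-\int_0^\infty e^{-sm(\go)}\,b\big(e^sT,\theta+s\alpha(\go),\go\big)\,ds .
\]
It belongs to $S^{m'}$, because the integrand decays exponentially in $s$ and differentiation only brings powers of $s$.
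We can therefore remove the errors one after another by terms $v_j\in\cI^{m_0-j/3}$. An asymptotic sum $v\sim\sum_jv_j$ has principal symbol $a_0$, and $Kv$ is smooth.

We check the hypotheses of Proposition \ref{prop:spec} on a slightly smaller interval. We have just proved (2).
Both $v$ and $\cS v$ lie in $\cI^{m_0}$, so (1) follows from \eqref{eq:WF}, from $T>0$, and from $g_\go\ge0$ on $O_\go$.
Suppose that $\cS v$ is smooth over a subinterval. Then so is $(\frac12+\cD)v=Kv-\cW\cS v$.
In each of the three cases, one of $\cS$ and $\frac12+\cD$ has a nowhere vanishing principal symbol. Hence $a_0\in S^{m_0-1/3}$ over the subinterval, which is false. This proves (3).
Finally, $a_0$ is nowhere of order $m_0-1/3$, so the singular support of $v$ is $\{(x,\go)\mid x\in\gamma_\go\}$. \qed

\subsection{Proof of Theorem \ref{theo:main}}\label{ss:proof}
Part (a) follows from Proposition \ref{prop:generic} and Theorem \ref{theo:attr}.

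The intersection of the sets $\mathcal C_J$, over all intervals $J\subset\cJ$ with rational endpoints, is a dense $G_\delta$ subset of $\mathcal C$.
For $D$ in this set, the frequencies that have an attractor are dense in $\cJ$. They belong to $\gs_{ac}(\cP)$, which is closed, symmetric, and contained in $[-\go_+,\go_+]$. This gives (b).

For the same $D$, the union of the sets $\{c>0\}$ given by Theorem \ref{theo:attr} is open and dense in $\cJ$. On this union, (c) follows from Proposition \ref{prop:spec}(b). \qed

\section{The case of complete modes}\label{sec:complete}

Our results also restrict every individual body whose modes are complete.

\begin{theorem}\label{theo:poncelet}
Let $D\in\mathcal C$. Assume that $\cP$ has no absolutely continuous spectrum in an open interval $J\subset\cJ$; this holds in particular if the eigenvectors are complete.
Then, for every $\go\in J$, if one null curve of $q_\go$ on $\pa D$ closes up after being continued through its cusps, all of them do.
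\end{theorem}

\begin{proof}
Otherwise Lemma \ref{lem:circle} gives an attractor at a frequency of $J$, and Theorem \ref{theo:attr} applies.
\end{proof}

For inertial waves with $\Omega$ vertical, these are the curves whose unit tangent satisfies $w_3^2=1-\go^2/f^2$. Completeness of the inertial modes thus requires the closure property for the curves of every constant slope.

On an ellipsoid in Minkowski space, this closure property is the Poncelet-type theorem of Genin, Khesin and Tabachnikov \cite{GKT}, who derived it from the integrability of the geodesic flow.
Theorem \ref{theo:poncelet} shows that it also follows from the completeness of the polynomial inertial modes \cite{BR,Ive}.

\section{Perspectives for future work}\label{sec:persp}

When the fluid is stratified and the rotation axis is tilted, our results do not cover the band $\go_*<|\go|<N$.
There, $W_\go\cdot w$ changes sign on the conic $\{g_\go=0\}$, and we expect Kelvin waves and whispering gallery waves to exchange energy.

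We have not shown that the spectrum is \emph{purely} absolutely continuous near the frequency of an attractor, nor described the response to an arbitrary force. For $\go>\go_-$, this would require an understanding of the rays that cross the interior.

Finally, it is natural to ask whether ellipsoids are the only bodies of $\mathcal C$ with complete modes.
Theorem \ref{theo:poncelet} relates this question to a rigidity problem similar to Birkhoff's conjecture for billiards.
It cannot settle the question alone: if $\Omega$ is vertical, every body of revolution about the vertical axis has the closure property by symmetry.

\appendix
\section{Airy integrals}

We use the following representation of products of Airy functions \cite{Rei}. For real $\zeta$,
\begin{equation}\label{eq:reid}
\int_0^\infty e^{i(\zeta Y+Y^3/12+\pi/4)}\,Y^{-1/2}\,dY=2\pi^{3/2}\Ai(\zeta)\big(\Ai(\zeta)+i\Bi(\zeta)\big).
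\end{equation}
With $\hbar=\gl^{-1/3}$ and $y=\varsigma\hbar Y$, the integral \eqref{eq:new} with the phase \eqref{eq:Psi} takes the form considered in the next lemma.

\begin{lemma}\label{lem:osc}
Let $k(y)$ and $\zeta(y,\epsilon)$ be smooth real functions, which depend smoothly on parameters in a compact set, with $k(0)\ne0$. Let $\nu>0$, and let $u$ be smooth and supported in a sufficiently small fixed neighbourhood of $0$. Then
\[
\int_0^\infty\exp i\big(Y^3k(\hbar Y)+Y\zeta(\hbar Y,\hbar^2)\big)\,Y^{\nu-1}\,u(\hbar Y)\,dY
\]
is a smooth function of the parameters and of $\hbar$, up to $\hbar=0$. Each derivative is bounded by a $C^l$ norm of $u$. The value at $\hbar=0$ is the oscillatory integral obtained by putting $\hbar=0$.
\end{lemma}

\begin{proof}
Bounded values of $Y$ cause no difficulty. For large $Y$ in the support, and uniformly in $\hbar$, the phase is a symbol of order $3$ in $Y$ whose derivative is bounded below in modulus by a multiple of $Y^2$. The factor $u(\hbar Y)$ is a symbol of order $0$.
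A derivative in $\hbar$ or in a parameter raises the order of the amplitude by at most $4$, and an integration by parts in $Y$ lowers it by $3$.
After enough integrations by parts, dominated convergence applies.
\end{proof}

\begin{thebibliography}{MBSL97}

\bibitem[BB91]{BaBu} V.~M. Babi\v c and V.~S. Buldyrev, \emph{Short-wavelength diffraction theory}, Springer, 1991.

\bibitem[BMH25]{BMH} N.~Bratspiess, L.~R.~M. Maas and E.~Heifetz, \emph{On internal wave whispering gallery modes in channels and critical-slope wave attractors}, arXiv:2510.07218.

\bibitem[BR17]{BR} G.~Backus and M.~Rieutord, \emph{Completeness of inertial modes of an incompressible inviscid fluid in a corotating ellipsoid}, Phys. Rev. E \textbf{95} (2017), 053116.

\bibitem[CS20]{CS} Y.~Colin de Verdi\`ere and L.~Saint-Raymond, \emph{Attractors for two-dimensional waves with homogeneous Hamiltonians of degree 0}, Comm. Pure Appl. Math. \textbf{73} (2020), 421--462.

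\bibitem[CV24]{CV24} Y.~Colin de Verdi\`ere and J.~Vidal, \emph{On gravito-inertial surface waves}, arXiv:2402.12992.

\bibitem[CV26]{CV26} Y.~Colin de Verdi\`ere and J.~Vidal, \emph{The spectrum of the Poincar\'e operator in an ellipsoid}, J. Spectr. Theory \textbf{16} (2026), 751--776.

\bibitem[DWZ25]{DWZ} S.~Dyatlov, J.~Wang and M.~Zworski, \emph{Mathematics of internal waves in a 2-dimensional aquarium}, Anal. PDE \textbf{18} (2025), 1--92.

\bibitem[DZ19]{DZ} S.~Dyatlov and M.~Zworski, \emph{Microlocal analysis of forced waves}, Pure Appl. Anal. \textbf{1} (2019), 359--384.

\bibitem[FL24]{FL} B.~Favier and S.~Le Diz\`es, \emph{Inertial wave super-attractor in a truncated elliptic cone}, J. Fluid Mech. \textbf{980} (2024), A6.

\bibitem[Fok02]{Fok} M.~V. Fokin, \emph{Hamiltonian systems in the theory of small oscillations of a rotating ideal fluid I, II}, Mat. Tr. \textbf{4} (2001), no.~2, 155--206, and \textbf{5} (2002), no.~1, 167--204.

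\bibitem[Gal14]{Gal} J.~Galkowski, \emph{Distribution of resonances in scattering by thin barriers}, arXiv:1404.3709.

\bibitem[GKT07]{GKT} D.~Genin, B.~Khesin and S.~Tabachnikov, \emph{Geodesics on an ellipsoid in Minkowski space}, Enseign. Math. \textbf{53} (2007), 307--331.

\bibitem[Gre68]{Gre} H.~P. Greenspan, \emph{The theory of rotating fluids}, Cambridge University Press, 1968.

\bibitem[H\"or85]{Hor} L.~H\"ormander, \emph{The analysis of linear partial differential operators I--IV}, Springer, 1983--1985.

\bibitem[Ive17]{Ive} D.~Ivers, \emph{Enumeration, orthogonality and completeness of the incompressible Coriolis modes in a tri-axial ellipsoid}, Geophys. Astrophys. Fluid Dyn. \textbf{111} (2017), 333--354.

\bibitem[JW26]{JW} M.~J\'ez\'equel and J.~Wang, \emph{Stationary internal waves in a two-dimensional aquarium at low viscosity}, arXiv:2601.07391.

\bibitem[KH95]{KH} A.~Katok and B.~Hasselblatt, \emph{Introduction to the modern theory of dynamical systems}, Cambridge University Press, 1995.

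\bibitem[Li24]{Li} Z.~Li, \emph{Internal waves in aquariums with characteristic corners}, arXiv:2402.01896.

\bibitem[MBSL97]{MBSL} L.~R.~M. Maas, D.~Benielli, J.~Sommeria and F.-P.~A. Lam, \emph{Observation of an internal wave attractor in a confined, stably stratified fluid}, Nature \textbf{388} (1997), 557--561.

\bibitem[ML95]{ML} L.~R.~M. Maas and F.-P.~A. Lam, \emph{Geometric focusing of internal waves}, J. Fluid Mech. \textbf{300} (1995), 1--41.

\bibitem[PMD19]{PMD} G.~Pillet, L.~R.~M. Maas and T.~Dauxois, \emph{Internal wave attractors in 3D geometries: a dynamical systems approach}, arXiv:1911.00939.

\bibitem[Poi85]{Poi} H.~Poincar\'e, \emph{Sur l'\'equilibre d'une masse fluide anim\'ee d'un mouvement de rotation}, Acta Math. \textbf{7} (1885), 259--380.

\bibitem[Ral73]{Ral} J.~V. Ralston, \emph{On stationary modes in inviscid rotating fluids}, J. Math. Anal. Appl. \textbf{44} (1973), 366--383.

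\bibitem[Rei95]{Rei} W.~H. Reid, \emph{Integral representations for products of Airy functions}, Z. Angew. Math. Phys. \textbf{46} (1995), 159--170.

\bibitem[Rhi70]{Rhi} P.~Rhines, \emph{Edge-, bottom-, and Rossby waves in a rotating stratified fluid}, Geophys. Fluid Dyn. \textbf{1} (1970), 273--302.

\bibitem[Sob54]{Sob} S.~L. Sobolev, \emph{On a new problem of mathematical physics}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{18} (1954), 3--50.

\bibitem[Tro95]{Tro} S.~D. Troitskaya, \emph{On non-almost-periodicity of solutions of the Sobolev problem in domains with edges}, Russian Acad. Sci. Izv. Math. \textbf{45} (1995), 97--124.

\bibitem[VC24]{VC} J.~Vidal and Y.~Colin de Verdi\`ere, \emph{Inertia-gravity waves in geophysical vortices}, Proc. R. Soc. A \textbf{480} (2024), 20230789.

\end{thebibliography}

\end{document}
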